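\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\def\R{\mathbb R}
\def\G{\Gamma}
\def\e{\varepsilon}
\def\cH{\mathcal H}
\def\cP{\mathcal P}

\begin{document}
\title{On singular limits of embedded minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for generic metrics on a closed orientable $3$-manifold, a connected singular stationary integral varifold whose singularities are all classical is a limit of closed embedded minimal surfaces if and only if it is a cycle mod $2$. Any number of faces may meet along a singular curve, with any angles and multiplicities. In particular, every soap film with only triple curves, taken with multiplicity two, is such a limit, even if it is strictly stable.
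\end{abstract}
\maketitle

\section{Introduction}

Min-max theory produces minimal surfaces as varifold limits, and much of the work in applying it lies in deciding which limits can occur. Ketover--Liokumovich \cite{KL} and Ketover--Liokumovich--Song \cite{KLS}, in their work on the Pitts--Rubinstein conjecture, had to understand surfaces close to a strictly stable minimal surface with multiplicity. One ingredient in \cite{KL}, due to Marques--Neves \cite{MN}, is that a smooth two-sided strictly stable surface with multiplicity is isolated among stationary integral varifolds.

Limits of embedded minimal surfaces of bounded area need not be smooth. Lawson's Heegaard surfaces $\xi_{g,1}$ converge to two crossing great spheres, and Pitts--Rubinstein \cite{PR} described further singular limits in $\mathbb S^3$ by equivariant min-max. Without symmetry, Traizet \cite{T} desingularized families of vertical planes. Kapouleas \cite{Kap} announced a general theorem for nondegenerate surfaces of multiplicity one crossing transversally along double curves. Kapouleas--Wiygul \cite{KW} treated several Clifford tori through a common circle under symmetry assumptions.

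A basic question is which stationary varifolds are limits of embedded minimal surfaces. We answer it for generic metrics when the singularities are classical.

Throughout, $M$ is a closed orientable $3$-manifold. An integral varifold $V=\sum m_i|F_i|$ is \emph{classical} if there is a nonempty smooth link $\G\subset M$ such that:
\begin{enumerate}
\item the \emph{faces} $F_i$ are finitely many compact connected smoothly immersed surfaces, whose interiors are embedded, pairwise disjoint and disjoint from $\G$;
\item $\bigsqcup\partial F_i\to\G$ is a covering map;
\item at each point of $\G$ the inward conormals $\eta$ of the faces are distinct, and there are at least three of them.
\end{enumerate}
Such a $V$ is stationary exactly when the faces are minimal and $\sum m\,\eta=0$ along $\G$. It is a \emph{cycle mod $2$} when $\sum m$ is even at each point of $\G$.

\begin{thm}[Singular Limits]\label{main}
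For a $C^\infty$-generic metric on $M$ the following holds. Let $V$ be a stationary classical varifold with connected support. Then $V$ is a varifold limit of closed connected embedded minimal surfaces if and only if $V$ is a cycle mod $2$.
\end{thm}

The approximating surfaces have multiplicity one and are not normalized, so their areas converge to the mass of $V$. Since the limit is singular, their Morse indices tend to infinity \cite{Sh}.

\begin{cor}[Doubled Varifolds]\label{double}
For a generic metric, $2V$ is a limit of closed connected embedded minimal surfaces for every stationary classical $V$ with connected support. If $M$ is a $3$-sphere of positive Ricci curvature, these are unstable minimal Heegaard surfaces.
\end{cor}

The isolation of strictly stable surfaces therefore fails once there is a triple curve:

\begin{cor}[Strictly Stable Soap Films Are Not Isolated]\label{film}
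Every $M$ carries a nonempty open set of metrics containing a strictly stable soap film $V$ made of three disks meeting at $120^\circ$. For a generic metric in this set, $2V$ is a limit of closed embedded minimal surfaces.
\end{cor}

\begin{rmk}
When all multiplicities are one and four faces meet along each curve, Theorem \ref{main} is a generic form of Kapouleas' theorem, and we do not claim that case as new. The new content is the treatment of arbitrary junctions and multiplicities. The theorem is not a full answer to the question above. We do not prove it for every metric, and we do not treat point singularities such as the tetrahedral points of soap films.
\end{rmk}

The paper is organized as follows. Section \ref{books} states the Gluing Proposition and explains the main ideas. Section \ref{towers} concerns the local models. Sections \ref{formal} and \ref{absorb} prove the Gluing Proposition. In Section \ref{cross} we remove self-intersections, and in Section \ref{app} we prove the results above.

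\section{Gluing along books}\label{books}

\subsection{Accessible varifolds}
Call a varifold $V$ \emph{accessible} for $g$ if there are metrics $g_i\to g$ in $C^\infty$ and closed connected embedded $g_i$-minimal surfaces converging to $V$. By a diagonal argument, if $g_i\to g$, $V_i\to V$ and $V_i$ is accessible for $g_i$, then $V$ is accessible for $g$. A Baire argument in the spirit of Irie--Marques--Neves \cite{IMN} will reduce Theorem \ref{main} to proving accessibility.

\subsection{Books}
A \emph{book} consists of a compact minimally immersed surface $F$, a locally constant multiplicity $m:F\to\mathbb N$, and a possibly empty link $\G$ covered by $\partial F$. We require that at each point of $\G$ the conormals are distinct, at least three in number, and satisfy $\sum m\,\eta=0$. The components of $F$ are its faces.

Listed in cyclic order with multiplicity, the conormals at a point of $\G$ are the sides of a convex polygon with unit sides, in which flat angles are allowed. The polygon is \emph{special} if it is a parallelogram with side lengths $1$ and $m\ge2$. It is \emph{admissible} if it has an even number of unit sides and is not special. We use books of two types, both with admissible polygons.

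\begin{enumerate}
\item[(a)] The interior of each face is embedded and disjoint from $\G$. Interiors of distinct faces meet transversally along closed curves. Closed faces have multiplicity one.
\item[(b)] The book comes from a closed minimal surface with normal crossings, with $m=1$. The link $\G$ is a union of double curves, and $F$ is obtained by cutting the two sheets along it. Other sheets may cross $\G$ transversally.
\end{enumerate}

Let $\tilde F\to F$ be the $m$-sheeted cover consisting of triples $(x,\nu,i)$, with $\nu$ a unit normal at $x$ and $1\le i\le m$, modulo $(x,\nu,i)\sim(x,-\nu,m+1-i)$. Each component of $\tilde F$ covers its face at most twice.

Fix Fermi coordinates $(s,y)\in\G\times\R^2$, with $s$ arclength. Near its boundary a face is a graph $t=U_0(s,r)=O(r^2)$, where $y=r\eta+t\eta^\perp$. Graphs over $\tilde F$ are taken along a fixed transverse direction, equal to $\partial_t$ near the boundary.

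Fix a linear extension of normal fields $\xi$ along $\G$ to vector fields on $M$. Given $\xi$ and a graph function $u$ on $\tilde F$ vanishing on $\partial\tilde F$, vary the sheets by $u$ and the metric by $\mathcal L_\xi g$. Set
$$\mathcal D(\xi,u)=\Big(\delta H,\ \delta\textstyle\sum\eta\Big),$$
where the sum is over the sheets of $\tilde F$. The book is \emph{nondegenerate} if $\mathcal D$ is bijective on smooth sections.

\begin{lemma}\label{nondeg}
Suppose each face contains an open disk meeting no other point of $F$. Then the book is nondegenerate for metrics arbitrarily close to $g$.
\end{lemma}

\begin{proof}
The variation is equivalent to moving the sheets by $u$ and then by $\xi$. Let $v$ be the normal part of this motion, so that $v=\xi^\perp$ on $\partial\tilde F$. With $L$ the Jacobi operator,
$$\mathcal D=\Big(Lv,\ \sum\big(\nabla^\perp_\eta v+\langle\xi,\eta\rangle A(\eta,\eta)\big)\Big).$$
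The terms tangent to $\G$ cancel because $\sum\eta=0$.

The average of $v$ over the sheets solves the natural boundary problem of the second variation $Q$ of weighted area. The domain of $Q$ consists of the $H^1$ normal fields on $F$ whose trace has the form $\xi^\perp$. This problem is self-adjoint and elliptic, since it imposes Dirichlet and Robin conditions on complementary subbundles of boundary values. Thus $\mathcal D$ is bijective provided that $Q$ and the Dirichlet form of $L$ on $\tilde F$ have no kernel: solve first for $\xi$ and the average, and then solve the Dirichlet problem on each sheet.

Multiply $g$ by $\exp(\lambda\chi\,\mathrm{dist}_F^2)$, where $\chi\ge0$ is a bump function near each of the given disks. The book remains a book, and each of the two forms increases by a positive multiple of $\lambda\int\chi|v|^2$. By unique continuation, each becomes positive definite on its old nonnegative spectral subspace. For small $\lambda>0$ it remains negative definite on its old negative subspace. Hence it has no kernel.
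\end{proof}

\begin{prop}[Gluing]\label{glue}
Let $V$ be the varifold of a nondegenerate book of type (a) or (b). There are metrics $g_i\to g$ and closed immersed $g_i$-minimal surfaces $S_i\to V$ with the following property. For each small $\delta>0$ and all large $i$, the surface $S_i$ is the union of
\begin{enumerate}
\item a graph over $\tilde F$ minus its $\delta$-collar, tending smoothly to zero, and
\item an embedded surface in the $2\delta$-neighborhood of $\G$, with one component along each component of $\G$.
\end{enumerate}
\end{prop}

\subsection{Main ideas}
We replace $\G$ by a slowly varying Karcher saddle tower of size $\e$. A face of multiplicity $m$ corresponds to $m$ parallel ends of the tower. These ends lie at mutual distances of order $\e$, so the tower holds the sheets apart at the boundary of the face. This is why a stable face can occur with multiplicity while a closed strictly stable surface cannot.

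We solve the minimal surface equation to arbitrarily high order in $\e$ and absorb the remaining error into the metric. The Jacobi operator of the glued surface is never inverted. The sheets over a face may cross one another, and we remove these crossings one piece at a time using books of type (b).

\section{Saddle towers}\label{towers}

Write $(Y,z)$ for coordinates on $\R^2\times\R/2\pi\mathbb Z$. We use the following result of Karcher \cite{Kar} and P\'erez--Traizet \cite{PT}.

\begin{thm}[Saddle Towers]
Let $e_1,\dots,e_{2k}$ be the sides of an admissible polygon. There is a properly embedded minimal surface $T\subset\R^2\times\R/2\pi\mathbb Z$ of genus zero whose $2k$ ends are asymptotic to vertical half-cylinders with directions $e_j$. It is unique up to translation. It is the double, across two horizontal planes, of a disk conjugate to a Jenkins--Serrin graph.
\end{thm}

Thus $T$ is conformally a sphere punctured at points $p_j$ of the unit circle, and its Gauss map $\nu$ extends across the punctures. The vertical component $\nu_z$ is positive in the unit disk $D$ and zero on $\partial D$. Each end converges to its half-cylinder at rate $e^{-R}$, where $R=\langle Y,e_j\rangle$.

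Parallel ends have distinct asymptotic half-cylinders. Otherwise their difference is a positive $O(e^{-R})$ solution of an elliptic equation that has no zeroth order term and is asymptotic to Laplace's equation. This contradicts comparison with the subsolution $e^{-R/2}$.

The next lemma follows the conjugation argument of Montiel--Ros \cite{MR} and Cos\'in--Ros \cite{CR}.

\begin{lemma}\label{kernel}
Every bounded Jacobi field on $T$ has the form $\langle c,\nu\rangle$ with $c\in\R^3$.
\end{lemma}

\begin{proof}
Such a field $f$ extends to a solution of $\Delta f+|d\nu|^2f=0$ on the sphere. Its odd part under the reflection vanishes on $\partial D$. Since $\nu_z$ is a positive Dirichlet solution, the odd part is a multiple of $\nu_z$. So assume $f$ is even.

The $\R^3$-valued form $*(f\,d\nu-\nu\,df)$ is closed. Let $W$ be a primitive on $D$. Then $\langle\Delta W,\nu\rangle=0$ and $\langle dW,d\nu\rangle=0$, so $\langle W,\nu\rangle$ is a Jacobi field. On $\partial D$ the normal derivative of $f$ vanishes and that of $\nu$ is vertical. Hence the horizontal part of $W$ is constant on $\partial D$, and we take it to be zero. Now $\langle W,\nu\rangle$ vanishes on $\partial D$, so after a vertical translation of $W$ it vanishes identically.

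Differentiating gives $\langle W,d\nu\rangle=*df$. Away from branch points, $W$ is therefore the rotated gradient of $f$ for the metric $h$ pulled back by $\nu$. The tangential part of $dW$ is $f*d\nu$, so $\nabla^2f$ is a multiple of $h$. The equation for $f$ gives $\nabla^2f=-fh$. Thus $f\nu+\nabla f$ is a constant vector $c$.
\end{proof}

\begin{lemma}\label{family}
Along $\G$, towers with the polygons of the book can be chosen to depend smoothly on $s$.
\end{lemma}

\begin{proof}
Up to translation, $T$ is parametrized by the harmonic map
$$X(\zeta)=\Big(-\sum e_j\log|\zeta-p_j|,\ \sum(-1)^j\arg(\zeta-p_j)\Big).$$
Its Hopf differential is real on $\partial D$ and has at most simple poles at the $p_j$. So conformality is a system of $2k-3$ equations for the $p_j$ modulo M\"obius transformations, which form a space of dimension $2k-3$.

A solution of the linearized system has bounded normal part, which is a translation by Lemma \ref{kernel}. After subtracting this translation, the variation is tangential. It is then a holomorphic vector field on the sphere, and so is trivial.

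The implicit function theorem gives local smooth families. They are embedded, because the pattern of parallel ends is constant along $\G$ and parallel ends are separated. By uniqueness, the translates of the towers form a bundle over $\G$ with connected fibers. Such a bundle has a smooth section.
\end{proof}

Let $\cP$ be the space of smooth functions on $T$ which on each end are the sum of a polynomial in $R$ and a function decaying, with all derivatives, faster than any power of $R$. We call the coefficient of $R$ the \emph{slope}.

Vary the flat metric by a constant tensor $\kappa$, and tilt the ends with slopes $b=(b_j)$. Let $H'(\kappa)$ be the variation of mean curvature caused by $\kappa$; it decays exponentially. Let $B(\kappa,b)\in\R^2$ be the variation of the sum of the unit conormals of the ends.

\begin{lemma}[Linear Theory]\label{linear}
There is a linear map $c:\cP\to\R^2$ with the following property. If $E\in\cP$, $\int_TE\nu_z=0$ and $B(\kappa,b)=c(E)$, then
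$$Lf+H'(\kappa)=E$$
has a solution $f\in\cP$ with slopes $b$. It can be chosen smoothly in parameters.
\end{lemma}

\begin{proof}
By Fourier series on the ends, choose $f^E\in\cP$, linear in $E$ and with zero slopes, so that $E-Lf^E$ decays exponentially. Let $f^b$ equal $b_jR$ on the $j$th end. By Lemma \ref{kernel} and the Fredholm alternative on the compactified sphere, the remaining equation has a bounded solution, which lies in $\cP$, provided that
\begin{equation}\label{orth}
\int_T(E-Lf^E)\,\nu=\int_T\big(Lf^b+H'(\kappa)\big)\,\nu .
\end{equation}

In any flat metric, the integral of the mean curvature vector of a surface with such ends is the period times the sum of their conormals. Linearizing, the right side of \eqref{orth} is the period times $B(\kappa,b)$, a horizontal vector. The vertical part of the left side is $\int E\nu_z=0$, by Green's formula and the decay of $\nu_z$. Define $c(E)$ to be the horizontal part of the left side divided by the period.

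Normalizing the bounded solution against the kernel makes it unique, and hence smooth in parameters.
\end{proof}

\section{The formal solution}\label{formal}

\subsection{The two-scale equation}
We seek formal series
$$\xi=\sum_{j\ge1}\e^j\xi_j,\qquad u=\sum_{j\ge1}\e^ju_j,\qquad \omega=\sum_{j\ge0}\e^j\omega_j(s),\qquad f=\sum_{j\ge1}\e^jf_j .$$
We use the metric $g_\e$ obtained by pulling back $g$ by the time-one flow of $\xi$. The \emph{outer surface} is the graph of $u$ over $\tilde F$. Near the boundary it is $t=U(s,r)=U_0+u$.

To describe the \emph{inner surface}, put $Y=y/\e$ and introduce $\theta\in\R/2\pi\mathbb Z$. A hypersurface $\{G(s,Y,\theta)=0\}$ determines a surface in $M$ by the substitution
\begin{equation}\label{slice}
\theta=\e^{-1}\int_0^s\omega .
\end{equation}
On each component of $\G$ we require $\oint\omega_0=2\pi$ and $\oint\omega_j=0$ for $j\ge1$. The surface then closes up whenever $1/\e\in\mathbb N$.

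Let $\hat\partial=(\partial_{Y^1},\partial_{Y^2},\e\partial_s+\omega\partial_\theta)$. The mean curvature of this surface, multiplied by $\e$, is
\begin{equation}\label{H}
\cH=-\mu^{-1}\hat\partial_a(\mu\nu^a),\qquad \nu^a=\frac{g_\e^{ab}\hat\partial_bG}{|\hat\partial G|},\qquad\mu=\sqrt{\det g_\e}.
\end{equation}
The metric is evaluated at $(s,\e Y)$, so $\cH$ is smooth in $\e$ up to $\e=0$. At $\e=0$ it is the mean curvature of the cross-section $\{s=\mathrm{const}\}$ in the flat metric $dY^2+dz^2$, where $z=\theta/\omega_0$.

For the leading cross-section $T_s$ we take the tower of Lemma \ref{family} dilated by $1/\omega_0(s)$. Its parallel ends are ordered, which identifies the ends with the sheets of $\tilde F$. The full cross-section is the graph of $f$ over $T_s$, along a transverse direction equal to $\eta^\perp$ on the ends. Each $f_j$ will lie in $\cP$ and depend smoothly on $s$. The coefficients of $\cH$ then lie in $\cP$ as well.

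On an end, the inner surface has the form
$$t/\e=\sum_{j\ge0}\e^j\big(P_j(s,R)+w_j(s,R,\theta)\big),\qquad R=r/\e,$$
with $P_j$ polynomial in $R$ and $w_j$ rapidly decaying. Expand the outer surface in the same variables:
$$\e^{-1}U(s,\e R)=\sum_{j\ge0}\e^j\hat P_j(s,R).$$

\subsection{A conservation law}
The obstruction $\int E\nu_z$ in Lemma \ref{linear} is handled by the invariance of \eqref{H} under translation in $\theta$. This is the conservation of wave action from Whitham's modulation theory \cite{Wh}. Define
$$J(s)=\int\mu\,\nu^s\,G_\theta\,\delta(G)\,dY\,d\theta .$$
The fields $\hat\partial_a$ are divergence free and commute with $\partial_\theta$. Therefore
$$\hat\partial_a\big(\mu\nu^aG_\theta\,\delta(G)\big)=-\mu\cH G_\theta\,\delta(G)+\partial_\theta\big(\mu|\hat\partial G|\,\delta(G)\big).$$
Integrating in $(Y,\theta)$ gives
\begin{equation}\label{action}
\e\,J'(s)=-\int\mu\,\cH\,G_\theta\,\delta(G)\,dY\,d\theta .
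\end{equation}
Every coefficient of $G_\theta$ decays rapidly on the ends. So the boundary terms vanish and \eqref{action} holds as an identity of formal series.

At $\e=0$,
\begin{equation}\label{J0}
J=J_0=\int_{T_s}\nu_z^2=\frac{a(s)}{\omega_0(s)^2},
\end{equation}
where $a(s)>0$ is the same integral over the tower of period $2\pi$. Choose $\omega_0$ proportional to $\sqrt a$, with $\oint\omega_0=2\pi$. Then $J_0$ is locally constant.

\begin{prop}[Solution to All Orders]\label{series}
For a nondegenerate book with admissible polygons, the series can be chosen so that the inner and outer mean curvatures vanish to all orders and $P_j=\hat P_j$ for all $j$.
\end{prop}

\begin{proof}
Suppose the terms up to order $j$ have been chosen so that, with all higher terms set to zero,
\begin{enumerate}
\item[(i)] $\cH$ and the outer mean curvature are $O(\e^{j+1})$;
\item[(ii)] $J'=O(\e^{j+1})$;
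\item[(iii)] $P_i=\hat P_i$ for $i<j$, and $P_j-\hat P_j$ is independent of $R$.
\end{enumerate}
This holds for $j=0$. Write $\cH=-\e^{j+1}E+O(\e^{j+2})$. By (ii) and \eqref{action}, we have $\int_{T_s}E\nu_z=0$ for every $s$.

\smallskip
\emph{Step 1: the outer term and the curve.}
Prescribe $u_{j+1}=P_j-\hat P_j$ on $\partial\tilde F$, which completes the matching at order $j$. Write $u_{j+1}=u^0+u'$. Here $u^0$ extends these boundary values with $\partial_ru^0=0$ on the boundary, and $u'$ vanishes on the boundary.

Let $\kappa$ be the value of $\mathcal L_{\xi_{j+1}}g$ on $\G$, and let $b=\partial_ru'|_{r=0}$. By definition, $B(\kappa,b)$ is the second component of $\mathcal D(\xi_{j+1},u')$. The outer equation at order $j+1$ prescribes the first component. Since $\mathcal D$ is onto, we can solve the outer equation together with $B(\kappa,b)=c(E)$.

\smallskip
\emph{Step 2: the inner term.}
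Take $\omega_{j+1}=0$ for now. In \eqref{H}, derivatives of the metric and derivatives in $s$ carry an extra factor of $\e$. So the inner equation at order $j+1$ is
$$Lf_{j+1}+H'(\kappa)=E.$$
Lemma \ref{linear} gives a solution with slopes $b$.

The polynomial part of $\cH$ is the result of applying \eqref{H} to the graph of $\sum\e^iP_i$. This graph and the graph of $\sum\e^i\hat P_i$ both solve the equation through order $j+1$, and they agree through order $j$. Hence $\partial_R^2(P_{j+1}-\hat P_{j+1})=0$. The slopes agree by the choice of $b$, so (iii) holds for $j+1$.

\smallskip
\emph{Step 3: the period.}
Differentiate the family of dilated towers with respect to $\omega_0$. For any function $\omega_{j+1}(s)$, this gives a correction to $f_{j+1}$ with zero slopes which preserves the inner equation at order $j+1$. It changes $P_{j+1}$ only by a function of $s$.

By \eqref{J0}, this correction changes the coefficient $J_{j+1}$ by $-2J_0\omega_{j+1}/\omega_0$. Take
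$$\omega_{j+1}=\frac{\omega_0\,(J_{j+1}-C)}{2J_0},$$
with the constant $C$ chosen on each component of $\G$ so that $\oint\omega_{j+1}=0$. Now (i)--(iii) hold for $j+1$.
\end{proof}

\section{Absorbing the error}\label{absorb}

In this section we prove Proposition \ref{glue}. Truncate the series at a large order $N$, and let $\e=1/n\to0$. Below, constants may depend on $N$, but the exponents $C_l$ and $K$ do not.

\subsection{The approximate surface}
Use the inner surface \eqref{slice} where $r\le\sqrt\e$ and the outer surface where $r\ge2\sqrt\e$. Interpolate between the two graphs with a cutoff. This gives a closed immersed surface $S$, converging to $V$ as $\e\to0$, with $|\nabla^lA|\le C\e^{-1-l}$. We claim that in the metric $g_\e$
\begin{equation}\label{error}
\|H\|_{C^l(S)}\le C\e^{N/2-C_l}.
\end{equation}

On the outer part, and where $Y$ is bounded, this is Taylor's theorem. On an end with $R\le2\e^{-1/2}$, matching shows that the inner graph equals
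$$\e^{-1}U(s,\e R)+\sum_{j\le N}\e^jw_j+O(\e^{N/2-1}).$$
Adding $\sum\e^jw_j$ to the outer graph changes $\cH$ by a function whose $\e$-derivatives all decay rapidly in $R$. By Proposition \ref{series}, its Taylor coefficients vanish below order $N$, so it is $O(\e^N)$. On the interpolation region the $w_j$ are smaller than any power of $\e$. Derivatives are estimated in the same way, which proves \eqref{error}.

Away from the core of the tower, two sheets over the same face differ by $\e(w+O(\e))$ plus rapidly decaying terms. Here $w$ is the difference of their values of $u_1$. Since parallel ends are separated, $w\ne0$ on the boundary. Hence the part of $S$ corresponding to a small fixed collar is embedded, and its distinct sheets are at least $c\e$ apart.

\subsection{The near-intersection set}
Fix $c_0$ so small that intrinsic disks of radius $10c_0\e$ in $S$ are nearly flat graphs. Let $Z_\lambda$ be the set of $p\in S$ lying within distance $\lambda$ in $M$ of some $q\in S$ with $d_S(p,q)>c_0\e$.

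\begin{lemma}\label{thin}
There is $K>1$ such that $\mathrm{Area}(Z_{4\e^K})=o(\e^2)$.
\end{lemma}

\begin{proof}
We use the standard sublevel estimate. Suppose a function on a unit disk is bounded in $C^{d+1}$, and at each point some derivative of order at most $d$ is bounded away from zero. Then the set where its absolute value is less than $\lambda$ has area at most $C\lambda^{1/d}$.

Transverse crossings away from $\G$ contribute $O(\e^K)$.

In type (a), the only other contributions come from two sheets over one face. There $w$ is, up to a positive factor, a Jacobi field. It is nontrivial, because the face has nonempty boundary and $w\neq0$ there. By unique continuation, $w$ vanishes to order at most some $d$ at every point. The estimate applies to $w+O(\e)$ and gives area $O(\e^{(K-1)/d})$.

In type (b), the towers are Scherk's surfaces, and it remains to consider a sheet crossing $\G$. At scale $\e$ it converges to a plane transverse to the axis, and hence uniformly transverse to the ends. Any tangency is nondegenerate, since Scherk's surface has no flat points. Apply the estimate with $d=2$, on each disk of radius $c_0\e$, to the rescaled signed distance to the other sheet. Summing gives area $O(\e^{(K-1)/2})$.

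The lemma follows by taking $K$ large.
\end{proof}

\subsection{Proof of Proposition \ref{glue}}
Choose $\chi:S\to[0,1]$ equal to $1$ on $Z_{2\e^K}$ and supported in $Z_{4\e^K}$, with $|\nabla^l\chi|\le C\e^{-Kl}$. For a small normal field $v$, let $H(v)$ be the mean curvature of its graph. We solve
\begin{equation}\label{move}
H(v)=\Lambda\e^{-2}(1-\chi)v .
\end{equation}

Lemma \ref{thin} and the Sobolev inequality on disks of radius $c_0\e$ give
$$\int\chi|v|^2\le o(1)\int\big(\e^2|\nabla v|^2+|v|^2\big).$$
Since $|A|^2\le C\e^{-2}$, for a large fixed $\Lambda$ and small $\e$ we obtain
$$\int\big\langle -Lv+\Lambda\e^{-2}(1-\chi)v,\,v\big\rangle\ge\frac12\int\big(|\nabla v|^2+\e^{-2}|v|^2\big).$$
By local elliptic estimates, the inverse of this operator is bounded in H\"older norms by a fixed power of $\e^{-1}$. The constant in the quadratic estimate for $H(v)$ obeys a bound of the same kind. So for $N$ large, \eqref{error} and the contraction principle give a smooth solution of \eqref{move}, with $\|v\|_{C^l}\le C\e^{N/2-C_l}$ after enlarging $C_l$.

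The mean curvature vector $\vec H$ of the graph $S'$ obeys a bound of the same form, and it vanishes over $Z_{2\e^K}$. Over its support, the normal segments of length $\e^K/2$ are disjoint from one another and meet $S'$ only at their base points. Let $\beta$ be a cutoff equal to $1$ near $0$ and supported in $[0,1/4]$. On these segments set
$$\phi(\exp_p\mathbf n)=\tfrac12\langle\vec H(p),\mathbf n\rangle\,\beta(|\mathbf n|/\e^K),$$
and put $\phi=0$ elsewhere. Then $\vec H=2(\nabla\phi)^\perp$ on $S'$, so $S'$ is minimal for $e^{2\phi}g_\e$.

For any given $l$, if $N$ is large then $\phi$ and $v$ tend to zero in $C^l$ as $\e\to0$. Also $g_\e\to g$ smoothly. The perturbation $v$ is too small to affect embeddedness near $\G$. A diagonal sequence in $l$ completes the proof. \qed

\section{Removing self-intersections}\label{cross}

A closed immersed surface is \emph{simple} if each component contains a point that is not a multiple point. Call a simple closed minimal surface \emph{layered} if it contains disjoint compact subsurfaces $\Omega_1,\dots,\Omega_r$ such that:
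\begin{enumerate}
\item every multiple point lies in the interior of some $\Omega_i$;
\item the immersion is at most two-to-one on each $\Omega_i$.
\end{enumerate}
These conditions persist under small perturbations of the immersion. Triple points involving different $\Omega_i$ are allowed.

We use White's transversality theorem \cite{W2}: for a generic metric in any conformal class, every simple closed minimal immersion has normal crossings.

\begin{prop}\label{layer}
A layered minimal surface $S$ is accessible, provided that its image, and the image of every nearby immersion, is connected.
\end{prop}

\begin{proof}
Lemma \ref{nondeg}, with $\G=\emptyset$, makes $S$ nondegenerate. It then persists under small changes of metric, so by White's theorem we may assume it has normal crossings.

Suppose $\Omega_i$ is not embedded. By (1) and (2), its self-intersections form a link $\G$. Cutting $\Omega_i$ along $\G$ turns $S$ into a book of type (b). Apply Lemma \ref{nondeg} and Proposition \ref{glue}. We obtain a layered surface arbitrarily close to $S$, minimal for an arbitrarily close metric, in which $\Omega_i$ is replaced by an embedded piece.

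The other $\Omega_j$ change by a smoothly small amount, so those that were embedded remain embedded. The towers are connected and the other transverse crossings persist, so the connectedness hypothesis is preserved.

In this way we make every $\Omega_i$ embedded. The immersion is then at most two-to-one on $\Omega_1\cup\Omega_2$. Merge these two pieces and repeat. When a single embedded piece remains, the surface is embedded and connected.
\end{proof}

Let $V$ be a stationary classical cycle mod $2$ with connected support. A polygon of $V$ is special exactly when four faces meet with multiplicities $1,m,1,m$ in cyclic order and $m\ge2$. This condition depends only on the component of $\G$. Along such a component, opposite faces join smoothly.

Join them along every such component, and call the resulting surfaces \emph{extended faces}. Multiplicity is constant on an extended face, and the two sheets at a special curve have different multiplicities. Hence each extended face has embedded interior.

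\begin{prop}\label{access}
If every closed extended face of $V$ has multiplicity one, then $V$ is accessible.
\end{prop}

\begin{proof}
The extended faces and the non-special components of $\G$ form a book of type (a). Apply Lemma \ref{nondeg} and Proposition \ref{glue}.

The resulting surfaces have no multiple points near the towers. Each component either contains a tower or is close to a closed face of multiplicity one, so the surfaces are simple. Let the $\Omega_i$ be the graphs over the components of $\tilde F$, with a small collar removed. Each has at most two sheets over an embedded face, so the surfaces are layered.

The towers are connected, the crossings along the special curves are transverse, and the support of $V$ is connected. So the connectedness hypothesis of Proposition \ref{layer} holds. Thus the surfaces are accessible, and so is their limit $V$.
\end{proof}

\section{Applications}\label{app}

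\begin{lemma}\label{baire}
For generic $g$, every accessible varifold is a limit of closed connected embedded $g$-minimal surfaces.
\end{lemma}

\begin{proof}
Let $\mathcal O$ range over a countable base for the space of varifolds. Let $\mathcal G_{\mathcal O}$ be the set of metrics having a nondegenerate closed connected embedded minimal surface in $\mathcal O$. This set is open, so its boundary is nowhere dense. Take $g$ outside all these boundaries.

If $V\in\mathcal O$ is accessible for $g$, then $g\in\overline{\mathcal G_{\mathcal O}}$ by Lemma \ref{nondeg}. Hence $g\in\mathcal G_{\mathcal O}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
White \cite{W1} proved that a varifold limit of stationary integral varifolds without boundary mod $2$ has no boundary mod $2$. This gives necessity.

For sufficiency, let $g$ be as in Lemma \ref{baire}. Write $V=V_0+W_1+\dots+W_q$, where $V_0$ is obtained by lowering the multiplicity of each closed extended face to one and the $W_i$ are the removed copies. The extended faces of $V_0$ of multiplicity at least two are extended faces of $V$ with nonempty boundary. By Proposition \ref{access}, $V_0$ is accessible.

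Suppose $V'=V_0+W_1+\dots+W_{i-1}$ is accessible, and let $W=W_i$. By Lemma \ref{baire}, there are connected embedded $g$-minimal surfaces $S_n\to V'$. For large $n$ we have $S_n\ne W$, because $V'$ has singular support.

We claim that $S_n$ meets $W$ for large $n$. Since the support of $V$ is connected and singular, another sheet crosses $W$ along a special curve. Take a small ball centered on this curve. If the claim fails, then along a subsequence the part of $S_n$ on one side of $W$ converges to a stationary integral varifold in the ball. This limit is a half-sheet transverse to $W$ plus an integral varifold supported in $W$. Test it with a vector field which along $W$ is a nonnegative bump function times the unit normal. The part in $W$ contributes zero, since $W$ is minimal. The half-sheet contributes a nonzero boundary term, which is a contradiction.

By the maximum principle, $S_n$ passes from one side of $W$ to the other, so their intersection survives small perturbations. The surface $S_n\sqcup W$ is layered, with the two components as its pieces. By Proposition \ref{layer} it is accessible, and therefore so is $V'+W$. By induction $V$ is accessible, and Lemma \ref{baire} completes the proof.
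\end{proof}

\begin{proof}[Proof of Corollary \ref{double}]
The varifold $2V$ is a cycle mod $2$, so Theorem \ref{main} applies. In a $3$-sphere of positive Ricci curvature, every closed embedded minimal surface is unstable, and it is a Heegaard surface by Lawson's theorem \cite{L}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{film}]
Take three hemispheres in the round $\mathbb S^3$ meeting at $120^\circ$ along a great circle. They lie in the complement of a small ball. Embed this complement in $M$ and extend the metric.

Make the conformal change from the proof of Lemma \ref{nondeg}, with $\chi=1$ on the faces outside a thin collar of the circle. If the collar is thin and $\lambda$ is large, the trace and Poincar\'e inequalities show that $Q$ is positive definite. By the implicit function theorem, the film persists and remains strictly stable for all nearby metrics. Now apply Corollary \ref{double}.
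\end{proof}

\end{document}
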